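\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Qed}{\hfill \qedsymbol \medskip}

\begin{document}

\title{Quasi-states and Hamiltonian invariance:\\
a Gleason theorem for phase space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that on a symplectic manifold of dimension at least
four, every symplectic quasi-state is the sum of a measure and a
quasi-state invariant under all Hamiltonian diffeomorphisms. As a
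consequence, every symplectic quasi-state on $\R^{2n}$, $n\geq 2$, is
linear. Thus Gleason's theorem holds for the standard phase space of
classical mechanics with at least two degrees of freedom. The proof is
based on Poisson-commuting partitions of unity and uses no Floer theory.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec-intro}

Gleason's theorem \cite{Gl} says that a positive functional on quantum
observables which is additive on commuting pairs must be linear, once the
Hilbert space has dimension at least three. Replacing commutators by
Poisson brackets leads to the notion of a {\it symplectic quasi-state}.
Entov and Polterovich \cite{EP} showed that non-linear symplectic
quasi-states exist on $\C P^n$ and on some other closed manifolds, and
applied them to symplectic intersections. This is known as the
anti-Gleason phenomenon \cite{EPZ}.

On surfaces such functionals are plentiful, because the topological
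quasi-states of Aarnes \cite{Aa} are automatically symplectic
\cite[Theorem 8.1]{EP}. In higher dimensions the non-linear examples in
the literature come from Floer theory, and they are invariant under
Hamiltonian diffeomorphisms; see \cite{En,PR}, and \cite{Sh} for cotangent
disc bundles. This leaves two basic problems. Does the standard phase
space $\R^{2n}$, $n\geq 2$, carry a non-linear symplectic quasi-state? And
is Hamiltonian invariance a feature of the known construction, or is it
forced by the axioms? In this paper we solve both.

The closest earlier result is due to Dickstein and Zapolsky \cite{DZ}.
They proved that one particular soft construction, that of Aarnes, gives
no non-linear symplectic quasi-states in dimension at least four.
Gleason-type questions for finite-dimensional Lie algebras were studied in
\cite{EP-Lie}. As far as we know, linearity of {\it all} symplectic
quasi-states had not been established for any symplectic manifold of
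positive dimension.

Our starting point is the mechanism behind the non-displaceable fiber
theorem of \cite{EP}: a quasi-state is additive on a Poisson-commuting
partition of unity, so a set covered by commuting negligible pieces is
negligible. In \cite{EP} the partition is supplied by a moment map, and
the pieces are negligible thanks to Floer theory. Here we build the
partitions by hand, along the orbits of an arbitrary Hamiltonian flow. The
pieces become negligible after a measure is subtracted from the
quasi-state.

Throughout, $M$ is a symplectic manifold without boundary, not necessarily
compact, of {\bf dimension $2n\geq 4$}. We write $\Ham(M)$ for the group
of compactly supported Hamiltonian diffeomorphisms, and $\phi^s_u$ for the
flow of a function $u\in C_c^\infty(M)$. Darboux coordinates are denoted
by $(\theta,I,w)$ with $w=(x_1,y_1,\ldots)\in\R^{2n-2}$, and signs are
chosen so that $\dot\theta=\partial_I u$, $\dot I=-\partial_\theta u$. By
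$|w|$ we mean the maximum norm.

\medskip
\noindent {\sc Organization of the paper:} Section~\ref{sec-results}
states the results. Section~\ref{sec-measures} splits off the linear part
of a quasi-state. Section~\ref{sec-tubes} proves invariance of the
remaining part for functions with periodic flow.
Section~\ref{sec-bypass} shows how to create periodic motion by a small
perturbation, and Section~\ref{sec-general} treats arbitrary functions.
Section~\ref{sec-discussion} contains a discussion and open questions.

\section{Results on linearity and invariance}
\label{sec-results}

A functional $\zeta:C_c^\infty(M)\to\R$ is a {\it symplectic quasi-state}
if it has the following properties.

\medskip
\noindent {\bf Monotonicity:} $F\leq G$ implies $\zeta(F)\leq\zeta(G)$.

\medskip
\noindent {\bf Strong quasi-additivity:} $\{F,G\}=0$ implies
$\zeta(F+G)=\zeta(F)+\zeta(G)$.

\medskip
\noindent {\bf Finite mass:}
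$m(\zeta):=\sup\{\zeta(F):\ 0\leq F\leq 1\}<\infty$.

\medskip
\noindent For closed $M$ the mass equals $\zeta(1)$, and one usually
normalizes it to be $1$. We allow any finite mass. The invariance and
vanishing axioms of \cite{EP} are {\it not} assumed. A linear symplectic
quasi-state is the integral with respect to a finite Borel measure.

A set $X\subset M$ is {\it displaceable} if $\phi(X)\cap\overline
X=\emptyset$ for some $\phi\in\Ham(M)$.

\begin{thm}
\label{thm-gleason}
Every symplectic quasi-state on $\R^{2n}$, $n\geq 2$, is linear. The same
holds on every $M$ of dimension at least four whose compact subsets are
all displaceable.
\end{thm}

The theorem applies, for instance, to $N\times\R^2$ for any symplectic
manifold $N$ of positive dimension.

Neither hypothesis can be dropped. The quasi-state of \cite{EP} on $\C
P^n$ vanishes on functions with small support, and equals $1$ on functions
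equal to $1$ on the Clifford torus. Its restriction to $\C P^n\setminus\C
P^{n-1}$ is therefore a non-linear symplectic quasi-state on an open ball
of finite radius. On a surface, Poisson commutativity does not depend on
the area form. So for $n=1$ this example can be carried over to $\R^2$ by
any diffeomorphism.

Theorem~\ref{thm-gleason} is a consequence of the following structure
theorem, which is our main result.

\begin{thm}
\label{thm-structure}
Let $\zeta$ be a symplectic quasi-state on $M$, $\dim M\geq 4$. Then
\[
\zeta(F)=\int_M F\,d\mu+\zeta_0(F),
\]
where $\mu$ is a finite positive Borel measure and $\zeta_0$ is a
symplectic quasi-state satisfying $\zeta_0(F\circ\phi)=\zeta_0(F)$ for all
$F$ and all $\phi\in\Ham(M)$.
\end{thm}

\noindent {\bf Proof of Theorem~\ref{thm-gleason} (assuming
Theorem~\ref{thm-structure}):} Let $F\in C_c^\infty(M)$. For any $k$ there
are $\phi_1,\ldots,\phi_k\in\Ham(M)$ such that the functions
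$F\circ\phi_i$ have disjoint supports: at each step, displace the union of
the supports obtained so far. These functions commute, so
\[
k\,|\zeta_0(F)|=\Big|\zeta_0\Big(\sum_i F\circ\phi_i\Big)\Big|
\leq m(\zeta_0)\max|F|.
\]
The inequality is the Lipschitz property recalled in the next section.
Hence $\zeta_0=0$. \Qed

The next two statements show that non-linearity by itself produces
non-displaceable sets.

\begin{cor}
\label{cor-full}
Suppose $\zeta(F)=m(\zeta)$ for some $0\leq F\leq 1$ with displaceable
support. Then $\zeta$ is linear.
\end{cor}

\noindent {\bf Proof of the Corollary:} Using an exhausting sequence of
cut-off functions we get $m(\zeta)=\mu(M)+m(\zeta_0)$. Hence
$\zeta_0(F)=m(\zeta_0)$. Adding to $F$ a displaced copy of itself gives
$2\zeta_0(F)\leq m(\zeta_0)$. So $m(\zeta_0)=0$. \Qed

\begin{cor}
\label{cor-disp}
Let $M$ be closed and let $\zeta$ be dispersion-free, that is,
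$\zeta(1)=1$ and $\zeta(F^2)=\zeta(F)^2$ for all $F$. Then either $\zeta$
is the evaluation at a point, or $\zeta$ is $\Ham(M)$-invariant and
vanishes on all functions with displaceable support.
\end{cor}

\noindent {\bf Proof of the Corollary:} The functional
$h\mapsto\zeta(h\circ F)$ is a probability measure on $\R$ with zero
variance, so $\zeta(h\circ F)=h(\zeta(F))$.

Suppose $\mu\neq0$ and take $x\in\supp\mu$. If $F(x)\neq\zeta(F)$, choose
$h\geq 0$ with $h(\zeta(F))=0$ and $h(F(x))>0$. Then $0=\zeta(h\circ
F)\geq\int h\circ F\,d\mu>0$, which is absurd. So $\zeta$ is the
evaluation at $x$.

Suppose $\mu=0$. Then $\zeta$ is invariant. If $F$ has displaceable
support and $\zeta(F)\neq 0$, choose $0\leq h\leq 1$ with $h(0)=0$ and
$h(\zeta(F))=1$. The sum of $h\circ F$ and its displaced copy is at most
$1$, yet $\zeta$ takes the value $2$ on it. This is a contradiction. \Qed

\section{Quasi-measures and their linear part}
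\label{sec-measures}

We first recall some standard facts (cf.\ \cite{Aa}). Additivity gives
$\zeta(qF)=q\zeta(F)$ for rational $q$. If $\chi\geq0$, then comparing $F$
with $G\pm q\chi$ for rational $q>c$ yields
\begin{equation}
\label{eq-lip}
\{\chi,G\}=0,\quad |F-G|\leq c\chi\quad\Longrightarrow\quad
|\zeta(F)-\zeta(G)|\leq c\,\zeta(\chi).
\end{equation}
Taking $\chi=1$ near both supports, we see that $\zeta$ is
$m(\zeta)$-Lipschitz in the uniform norm. In particular it is linear on
Poisson-commutative subspaces.

The {\it quasi-measure} of an open set $U$ is
\[
\tau(U)=\sup\{\zeta(F):\ 0\leq F\leq 1,\ \supp F\subset U\}.
\]
It is monotone and additive on disjoint open sets, and
$\tau(U)=\sup_{U'\Subset U}\tau(U')$. For fixed $F$, the positive linear
functional $h\mapsto\zeta(h\circ F)$ on $C_c^\infty(\R\setminus\{0\})$ is
a finite measure. For $t>0$ it assigns to $(t,\infty)$ and $(-\infty,-t)$
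the numbers $\tau(\{F>t\})$ and $\tau(\{F<-t\})$. Therefore
\begin{equation}
\label{eq-layer}
\zeta(F)=\int_0^\infty\big(\tau(\{F>t\})-\tau(\{F<-t\})\big)\,dt.
\end{equation}

\begin{defin}
{\rm A symplectic quasi-state is {\it proper} if for every $\eps>0$ every
compact set has a finite open cover $\{U_i\}$ with
$\sum\tau(U_i)<\eps$.}
\end{defin}

This notion and the next lemma are due to Grubb and LaBerge \cite{GL} in
the setting of compact spaces. We include a proof.

\begin{lemma}
\label{lem-dec}
Every symplectic quasi-state is the sum of a finite positive measure and a
proper symplectic quasi-state.
\end{lemma}

\noindent {\bf Proof:} Put $\mu(X)=\inf\sum\tau(U_i)$, where the infimum
is over countable open covers of $X$. This is an outer measure. Since
$\tau$ is monotone and additive on disjoint open sets, $\mu$ is additive
on sets at positive distance. So it is a Borel measure, and $\mu\leq\tau$
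on open sets.

Set $\tau_0=\tau-\mu$. For open sets $U'\Subset U\subset V$ we have
\[
\tau(V)\geq\tau(U')+\tau(V\setminus\overline{U'})
\geq\tau(U')+\mu(V)-\mu(U).
\]
Taking the supremum over $U'$ shows that $\tau_0$ is monotone. The
functional $\zeta_0(F)=\zeta(F)-\int F\,d\mu$ is given by \eqref{eq-layer}
with $\tau_0$ in place of $\tau$. Hence it is monotone, so it is a
symplectic quasi-state, and its quasi-measure is $\tau_0$.

A compact set $K$ has an open cover with $\sum\tau(U_i)<\mu(K)+\eps$. As
$\sum\mu(U_i)\geq\mu(K)$, we get $\sum\tau_0(U_i)<\eps$. It remains to
pass to a finite subcover. \Qed

Thus Theorem~\ref{thm-structure} reduces to the following statement, whose
proof occupies the next three sections.

\begin{thm}
\label{thm-proper}
Every proper symplectic quasi-state on $M$ is $\Ham(M)$-invariant.
\end{thm}

We shall use two features of proper quasi-states. First, their class is
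preserved by symplectomorphisms. Second, for every compact $K$ and
$\eps>0$ there is $\delta>0$ such that
\begin{equation}
\label{eq-small}
\sum_j\tau(V_j)<\eps\quad\text{for all disjoint open }V_j\subset K
\text{ of diameter}<\delta.
\end{equation}
To see this, let $\delta$ be a Lebesgue number of a cover from the
definition, and group together the sets $V_j$ lying in the same $U_i$.

\section{Thin tubes}
\label{sec-tubes}

A {\it cylindrical chart} is an open subset of $M$ symplectically
identified with $S^1\times\Omega$. Here $S^1=\R/\Z$ has coordinate
$\theta$, and $\Omega\subset\R\times\R^{2n-2}$ is an open set with
coordinates $(I,w)$.

The next lemma says that thin tubes around the circles $S^1\times\{pt\}$
are negligible. The difficulty is that a tube is long, and cutting it into
short pieces destroys commutativity. We repair this by attaching handles
to the tube. Overlaps are removed by a shift in the $w$-direction, as in
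symplectic folding \cite{Sch} and in Guth's embedding of a thickened
punctured torus \cite{Gu}.

\begin{lemma}
\label{lem-tubes}
Let $\zeta$ be proper, let $S^1\times\Omega$ be a cylindrical chart, and
let $\Omega_0\subset\Omega$ be compact. For every $\eps>0$ there are
finitely many functions $\chi_\alpha\in C_c^\infty(\Omega)$,
$0\leq\chi_\alpha\leq1$, such that the interiors of the sets
$\{\chi_\alpha=1\}$ cover $\Omega_0$ and
$\sum\zeta(\chi_\alpha)<\eps$.
\end{lemma}

\noindent {\bf Proof:} Choose a small $\delta$ with $1/\delta\in\Z$, and
then $\ell\ll\delta$. For
$\alpha=(I_\alpha,w_\alpha)\in\delta\Z\times\ell\Z^{2n-2}$ consider the
tube
\[
T_\alpha=S^1\times\{|I-I_\alpha|\leq\delta,\ |w-w_\alpha|\leq\ell\}.
\]
Keep only the tubes meeting $S^1\times\Omega_0$. Let $\chi_\alpha$ be
supported in $T_\alpha$ and equal to $1$ on the concentric tube of two
thirds of its size.

\medskip
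\noindent {\sc Claim:} There are pairwise commuting functions
$g_{\alpha,j}:M\to[0,1]$, indexed by $j$ modulo $1/\delta$, whose sum
equals $1$ on $T_\alpha$, and such that $g_{\alpha,j}$ is supported in
\[
B_{\alpha,j}=\{|\theta-j\delta|<2\delta,\ |I-I_\alpha|<5\delta,\
|w-w_\alpha|<7\ell\}.
\]

Granting the claim, we get
\[
\zeta(\chi_\alpha)\leq\zeta\Big(\sum_j g_{\alpha,j}\Big)
=\sum_j\zeta(g_{\alpha,j})\leq\sum_j\tau(B_{\alpha,j}).
\]
Each $B_{\alpha,j}$ meets a number of the others that is bounded in terms
of $n$. So these sets split into boundedly many families of pairwise
disjoint sets, all of diameter $O(\delta)$. The lemma now follows from
\eqref{eq-small}.

\medskip
We prove the claim for $\alpha=0$. Fix a smooth convex closed curve in the
rectangle $[0,\frac12]\times[-4,4]$ of the $(\theta,I)$-plane which meets
$\{|I|\leq3\}$ exactly in the two vertical segments $\theta=0$ and
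$\theta=\frac12$. Scale it by $\delta$ and shift it by $j\delta$ in the
$\theta$-direction. Let $t_j$ be the signed distance to the resulting
curve, positive inside. Put $N_j=\{|t_j|<r\}$, where $r\leq\delta/20$ is a
fixed small multiple of $\delta$. The annuli $N_j$ are disjoint.

Each $N_j$ meets $A=S^1\times(-2\delta,2\delta)$ in a left and a right
rectangle, and $t_j=\theta-j\delta$ on the left one. Let $S$ be the
symplectic surface obtained by gluing every $N_j$ to $A$ {\it along the
left rectangle only}.

Choose $\beta:S^1\to[0,1]$ with $|\beta'|=O(1/\delta)$, equal to $0$
within $\delta/10$ of the points $j\delta$, and equal to $1$ within
$\delta/10$ of the points $(j+\frac12)\delta$. Let $\Psi$ be the time-one
map of the Hamiltonian $5\ell\beta(\theta)y_1$. It shifts $x_1$ by
$\pm5\ell\beta(\theta)$, shifts $I$ by $-5\ell\beta'(\theta)y_1$, and
keeps the other coordinates. With $Q=\{|w|<2\ell\}$, define
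\[
\iota:S\times Q\to S^1\times\Omega,\qquad
\iota=\mathrm{id}\ \text{ on }A\times Q,\qquad
\iota=\Psi\ \text{ on }N_j\times Q.
\]
The two formulas agree over the left rectangles, so $\iota$ is a local
symplectomorphism.

It is also injective. Indeed, let $z\in N_j$ and $\Psi(z,w)\in A\times Q$.
The shift of $I$ is $O(\ell^2/\delta)$, so $|I(z)|<\frac52\delta$. Thus
$\theta(z)$ is within $r$ of $j\delta$ or of $(j+\frac12)\delta$. In the
second case $\Psi$ moves $w$ out of $Q$. In the first case
$\Psi(z,w)=(z,w)$, and $z$ lies in the left rectangle.

Define $\Theta:S\to S^1$ by $\Theta=\theta$ on $A$ and
$\Theta=j\delta+t_j$ on $N_j$. Let $\{a_j\}$ be a partition of unity on
$S^1$ such that $a_j$ is supported in
$(j\delta-\frac r2,(j+1)\delta+\frac r2)$. Then each $a_j\circ\Theta$ is
locally constant outside the compact set
\[
Y=\big(S^1\times[-\delta,\delta]\big)\cup\bigcup_j\{|t_j|\leq r/2\}
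\subset S.
\]
Let $\kappa$ be a compactly supported cut-off on $S$ equal to $1$ near
$Y$. At every point either $d\kappa$ or $d(a_j\circ\Theta)$ vanishes, so
$\kappa$ and the functions $a_j\circ\Theta$ all commute. Let $\kappa_Q$ be
a cut-off on $Q$ equal to $1$ for $|w|\leq\ell$. The push-forwards under
$\iota$ of the functions $(a_j\circ\Theta)\,\kappa\,\kappa_Q$ have all the
required properties. \Qed

Call $x\in M$ a {\it $G$-periodic point} if $x$ lies in a cylindrical
chart in which $G$ depends on $I$ only.

\begin{prop}
\label{prop-periodic}
Let $G,u\in C_c^\infty(M)$, and assume that every point of $\supp
u\cap\supp dG$ is $G$-periodic. Then $\zeta(G\circ\phi_u^s)=\zeta(G)$ for
all $s$ and all proper $\zeta$.
\end{prop}

\noindent {\bf Proof:} The quasi-states $F\mapsto\zeta(F\circ\phi_u^s)$
are proper as well. So it suffices to prove that
$s\mapsto\zeta(G\circ\phi^s_u)$ has derivative zero at $s=0$.

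By a fixed partition of unity, write $u$ as a sum of a function supported
outside $\supp dG$ and finitely many functions $u^i$, each supported in a
cylindrical chart where $G=G(I)$. The first summand commutes with $G$. In
each chart apply Lemma~\ref{lem-tubes}, and split $u^i$ further by a
partition of unity in the variables $(I,w)$. We obtain
$u=u_0+u_1+\ldots+u_p$, where $\{G,u_0\}=0$ and, for $\alpha\geq1$,
\[
\chi_\alpha=1\text{ on }\supp u_\alpha,\qquad\{G,\chi_\alpha\}=0,\qquad
|\{G,u_\alpha\}|\leq B,\qquad\sum_\alpha\zeta(\chi_\alpha)<\eps.
\]
Here $B=\max_i\max|\{G,u^i\}|$ does not depend on $\eps$.

Put $\psi_\alpha=\phi^s_{u_{\alpha+1}}\circ\ldots\circ\phi^s_{u_p}$, with
$\psi_p=\mathrm{id}$. Then $G\circ\phi^s_u=G\circ\psi_0+O(s^2)$ uniformly.
Further,
\[
|G\circ\psi_{\alpha-1}-G\circ\psi_\alpha|
\leq B|s|\,\chi_\alpha\circ\psi_\alpha,
\]
and $\chi_\alpha\circ\psi_\alpha$ commutes with $G\circ\psi_\alpha$. By
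\eqref{eq-lip},
\[
|\zeta(G\circ\phi^s_u)-\zeta(G)|
\leq B|s|\sum_\alpha\zeta(\chi_\alpha\circ\psi_\alpha)+O(s^2)
\leq B\eps|s|+o(s).
\]
Since $\eps$ is arbitrary, the derivative vanishes. \Qed

\section{Diverting the orbits}
\label{sec-bypass}

A general Hamiltonian has no periodic region. We now create one by a
local modification, in the spirit of Wilson's plugs \cite{Wi}. The orbits
that used to cross a given column are sent around it, and the column is
left with closed orbits only.

Fix a smooth non-decreasing function $h$ with $h=0$ on $(-\infty,-1]$ and
$h=1$ on $[0,\infty)$.

\begin{lemma}
\label{lem-model}
There is a smooth function $G:\R^{2n}\to[0,1]$, equal to $h(I)$ outside a
compact set, such that every point of $\supp dG$ in the column
$\{|\theta|\leq1,\ |w|\leq1\}$ is $G$-periodic.
\end{lemma}

\noindent {\bf Proof:} Let $Q=\{|w|\leq1\}$, and let $Q'$ be its translate
by $4$ in the $x_1$-direction. Choose a compactly supported function
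$K(w)$ whose time-one map restricts to this translation on $Q$. Choose a
cut-off $\chi(I)$ supported in $(-3,2)$ and equal to $1$ on $[-2,1]$. Put
$\Lambda=2+\max|\chi'K|$, and let $\beta(\theta)$ be a cut-off equal to
$1$ on $[-\Lambda,\Lambda]$. Denote by $\Psi$ the time-one map of
$\beta(\theta)\chi(I)K(w)$. A trajectory starting in the column stays in
$\{|\theta|<\Lambda\}$, so $I$ is constant along it.

Take a smooth convex disc $D$ in the $(\theta,I)$-plane with
\[
[-\Lambda,\Lambda]\times[0,3]\subset D\subset\{I\geq0\},
\]
and let $d$ be the signed distance to $\partial D$, positive outside. Let
$\kappa(\theta,I)$ be a cut-off equal to $1$ on $\{d\leq2\}$. The function
\[
g=h(-d)+(1-\kappa)\,h(I)
\]
takes values in $[0,1]$. It equals $h(I)$ outside a compact set, and also
on the half-strip $\Pi=\{|\theta|\leq\Lambda,\ I\leq3\}$. Let $\sigma(w)$
be a cut-off equal to $1$ near $Q'$ and to $0$ near $Q$. Set
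\[
G_1=(1-\sigma)\,h(I)+\sigma g,\qquad G=G_1\circ\Psi.
\]
Near $\{0\leq d\leq1\}\times Q'$ we have $G_1=h(-d)$. Action-angle
coordinates for $d$ show that all points of this set are $G_1$-periodic.

Let $x$ be a point of the column. If $I(x)\in[-1,0]$, then
$\Psi(x)\in\{0\leq d\leq1\}\times Q'$, so $x$ is $G$-periodic. If
$I(x)\leq2$ and $I(x)\notin[-1,0]$, then $\Psi(x)$ lies over the interior
of $\Pi$. There $G_1=h(I)$, which is constant near $\Psi(x)$. Finally, if
$I(x)>2$, then $\Psi(x)=x$ and $G_1=1$ near $x$. In the last two cases
$x\notin\supp dG$. \Qed

Fix an integer $R\geq2$ such that the cube $(-R,R)^{2n}$ contains the
compact set and the cylindrical chart from this lemma. It depends only on
$n$.

For open sets $U,V\subset M$ we write $U\prec V$ if $\tau(U)\leq\tau(V)$
for {\it every} proper symplectic quasi-state. This relation is
transitive, follows from inclusion, and is preserved when one
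symplectomorphism is applied to both sides.

From now on $F$ is a smooth function such that $\{F\geq\frac14\}$ is
compact, and all levels under consideration are greater than $\frac14$.
Write $\Sigma_c=\{F=c\}$, and let $\Phi_t$ be the flow of $F$. A {\it
$T$-box} at level $c$ is a Darboux chart
\[
(\theta,I,w)\in(-RT,RT)\times(-\delta,\delta)\times W,\qquad
W\subset\R^{2n-2}\text{ open},
\]
in which $F=c+I$. Its {\it core} is the part $\{|\theta|<T\}$. Every
embedded orbit segment $\Phi_{[-RT,RT]}(x)$ is the axis of a $T$-box:
complete $F$ to Darboux coordinates near $x$ and extend them along the
flow.

A {\it column of size $L$} in a $T$-box is a set $\{|\theta|\leq T,\
|w-w_0|\leq L\}$ such that the cube $\{|w-w_0|<RL\}$ lies in $W$. Its {\it
enlargement} is the part of the box lying over this cube.

\begin{prop}
\label{prop-column}
Suppose that $u$ is supported in finitely many columns of size $L$, lying
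in $T$-boxes at level $c$ and having pairwise disjoint enlargements. If
$|c'-c|+2RL^2/T<\delta$, then for all $s\in\R$
\[
\{F\circ\phi^s_u>c'\}\prec\{F>c'-2RL^2/T\}.
\]
\end{prop}

\noindent {\bf Proof:} Put $\eps=L^2/T$ and $c''=c'-R\eps$. In each
enlargement use the coordinates
\[
\theta/T,\qquad (F-c'')/\eps,\qquad (w-w_0)/L.
\]
They multiply the symplectic form by a constant. Let $G$ be the function
of Lemma~\ref{lem-model} in these coordinates, and let
$G=h((F-c'')/\eps)$ outside the enlargements. Then $0\leq G\leq1$, $G=1$
on $\{F>c'\}$, and $\supp G\subset\{F>c'-2R\eps\}$.
Proposition~\ref{prop-periodic} applies to $G$ and $u$, so
\[
\tau(\{F\circ\phi^s_u>c'\})\leq\zeta(G\circ\phi_u^s)=\zeta(G)
\leq\tau(\{F>c'-2R\eps\}).
\]
\Qed

The loss in this proposition does not depend on $s$, and it is small when
the boxes are long. Both facts are used below.

\section{Invariance of proper quasi-states}
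\label{sec-general}

We measure the rate of loss along the flow of $u$. Let $N_c(u)$ be the
infimum of all $\eta>0$ for which there is $\delta>0$ such that
\[
\{F\circ\phi^s_u>c'\}\prec\{F>c'-\eta|s|\}\qquad
\text{whenever }|s|<\delta,\ |c'-c|<\delta.
\]
This quantity has the following properties.

\begin{description}
\item[{\bf (Seminorm)}] $N_c$ is a seminorm on $C_c^\infty(M)$. Indeed,
$F\circ\phi^s_{u+v}=F\circ\phi^s_u\circ\phi^s_v+O(s^2)$ uniformly, and
$\prec$ is transitive and symplectically invariant.

\item[{\bf (Trivial bound)}] $N_c(u)\leq\max_{\Sigma_c}|\dot u|$, where
$\dot u$ is the derivative of $u$ along $\Phi_t$. For $\eta$ larger than
this maximum, the required relation is an inclusion.

\item[{\bf (Iteration)}] The set of $c$ with $N_c(u)<\eta$ is open. If it
contains $[a,b]$, then $\{F\circ\phi^s_u>b\}\prec\{F>a\}$ for
$\eta|s|\leq b-a$. To see this, choose one $\delta$ for the whole of
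$[a,b]$ and divide $s$ into small steps.
\end{description}

For a regular value $c$, the first two properties show that $N_c(u)$
depends only on $u|_{\Sigma_c}$. So we may regard $N_c$ as a seminorm on
$C^\infty(\Sigma_c)$. Put $\|u\|=\max|u|+\max|\dot u|$ for $u\in
C^\infty(\Sigma_c)$. In the three lemmas below $c$ is a regular value, and
$C$ denotes constants depending only on $n$.

\begin{lemma}
\label{lem-long}
Let $T\geq1$. If $u\in C^\infty(\Sigma_c)$ is supported in the cores of
finitely many pairwise disjoint $T$-boxes, then $N_c(u)\leq
C\|u\|/\sqrt T$.
\end{lemma}

\noindent {\bf Proof:} We may assume that $\|u\|=1$. Given a small
$s\neq0$, define $L$ by $L^2=|s|\sqrt T$. Fix a function $\rho\geq 0$
supported in $\{|w|\leq1\}$ whose integer translates sum to $1$. In each
box put
\[
\rho_k(w)=\rho(w/L-k),\qquad v_k(\theta)=u(\theta,Lk),\qquad
k\in\Z^{2n-2}.
\]
Let $\chi(I)$ be a fixed cut-off, supported in the $I$-range of the boxes
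and equal to $1$ near $0$. For each residue class $j$ in
$(\Z/2R\Z)^{2n-2}$ define, in all the boxes at once,
\[
u_j=\chi(I)\sum_{k\equiv j}v_k(\theta)\rho_k(w).
\]
For small $s$, every $u_j$ satisfies the hypothesis of
Proposition~\ref{prop-column}, and $L^2/T=|s|/\sqrt T$. Let $\psi$ be the
composition of all the maps $\phi^s_{u_j}$. Applying that proposition
$(2R)^{2n-2}$ times, we get for $c'$ near $c$
\begin{equation}
\label{eq-psi}
\{F\circ\psi>c'\}\prec\{F>c'-C|s|/\sqrt T\}.
\end{equation}

It remains to compare $\psi$ with $\phi^s_u$, where $u$ is extended to $M$
in any way. Both maps change $F$ by $O(s)$ everywhere, so only points near
$\Sigma_c$ matter. There $\chi=1$, and $\phi^s_{u_j}$ acts as follows. It
keeps $\theta$, moves $w$ by at most $C|s|/L$, and changes $I$ by exactly
$-s\sum_{k\equiv j}v_k'(\theta)\rho_k(w)$.

During the whole composition $w$ moves by at most $C|s|/L\leq CL$. Hence
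only boundedly many $k$ are involved, and each $\rho_k(w)$ changes by at
most $C|s|/L^2=C/\sqrt T$. Therefore
\[
\Big|F\circ\psi-F+s\sum_kv_k'(\theta)\rho_k(w)\Big|\leq C|s|/\sqrt T.
\]
The sum differs from $\partial_\theta u(\theta,w)$ by $O(L)$. On the other
hand, $F\circ\phi_u^s-F=-s(\partial_\theta u(\theta,w)+o(1))$ as $s\to0$
and $I\to0$. So near $\Sigma_c$
\[
|F\circ\psi-F\circ\phi^s_u|\leq|s|\big(C/\sqrt T+o(1)\big).
\]
Together with \eqref{eq-psi} this proves the lemma. \Qed

Next we pass from disjoint long boxes to an arbitrary region without short
closed orbits. The tool is a version of Rokhlin's tower construction.

\begin{lemma}
\label{lem-aperiodic}
Let $T\geq1$ and $u\in C^\infty(\Sigma_c)$. If $\supp u$ meets no closed
orbit of period at most $2RT$, then $N_c(u)\leq C\|u\|/\sqrt T$.
\end{lemma}

\noindent {\bf Proof:} By the Hahn--Banach theorem there is a linear
functional $\lambda$ with $|\lambda|\leq N_c$ and $\lambda(u)=N_c(u)$. By
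the trivial bound, $\lambda(v)=\int\dot v\,d\nu$ for a signed measure
$\nu$ on $\Sigma_c$ of total variation at most $1$. Fix $\eps>0$.

Every point of $\supp u$ is the center of a $T$-box. So there are $T$-boxes
and compact subsets $D_1,\ldots,D_p$ of their central sections
$\{\theta=I=0\}$ such that the sets $\Phi_{(-1,1)}(D_i)$ cover $\supp u$.
Inductively, put
\[
D_i'=D_i\setminus\Phi_{[-2RT,2RT]}(E_1\cup\ldots\cup E_{i-1}),
\]
and choose a compact set $E_i\subset D_i'$ so large that
$|\nu|\big(\Phi_{(-1,1)}(D_i'\setminus E_i)\big)<\eps/p$. This is possible
because $D_i'$ is relatively open in $D_i$. Then the compact sets
$\Phi_{[-RT,RT]}(E_i)$ are pairwise disjoint. Moreover,
\[
|\nu|(\supp u\setminus Z)<\eps,\qquad\text{where }
Z=\Phi_{[-2RT-1,\,2RT+1]}(E_1\cup\ldots\cup E_p).
\]

Shrink the boxes to pairwise disjoint $T$-boxes around the sets $E_i$. Let
$a_i(w)$ be a cut-off in the $i$-th box which equals $1$ near $E_i$. Fix a
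cut-off $b$ supported in $(-1,1)$ and equal to $1$ on
$[-\frac23,\frac23]$. Put
\[
g=\sum_i a_i(w)\,b(\theta/T),\qquad g_k=g\circ\Phi_{-kT},\qquad
|k|\leq2R+1.
\]
Then $\|g_k\|\leq C$, and $\sum g_k\geq1$ near $Z$. Fix a smooth function
$f$ with $f(t)=1/t$ for $t\geq1$, and set $u_k=u\,g_k\,f(\sum_l g_l)$.

We have $\|u_k\|\leq C\|u\|$. Each $u_k$ is supported in the cores of
pairwise disjoint $T$-boxes, namely the images of our boxes under
$\Phi_{kT}$. The remainder $u'=u-\sum u_k$ is supported in $\supp u$,
vanishes near $Z$, and satisfies $\|u'\|\leq C\|u\|$. By
Lemma~\ref{lem-long},
\[
N_c(u)=\lambda(u)\leq\sum_kN_c(u_k)+|\lambda(u')|
\leq C\|u\|/\sqrt T+C\eps\|u\|.
\]
Let $\eps\to0$. \Qed

Call $c$ a {\it good level} if it is a regular value and the linearized
Poincar\'e map of every closed orbit in $\Sigma_c$, taken within
$\Sigma_c$, has no root of unity among its eigenvalues.

\begin{lemma}
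\label{lem-good}
If $c$ is a good level, then $N_c=0$.
\end{lemma}

\noindent {\bf Proof:} By a partition of unity, we may assume that $u\in
C^\infty(\Sigma_c)$ is supported in the core of one $T_0$-box, where
$T_0>0$ may be small. Fix $T\geq1$, and call a closed orbit {\it short} if
its period is at most $2RT$. Let $W_0\subset W$ be a compact neighborhood
of the projection of $\supp u$.

By the implicit function theorem and compactness, we may shrink $\delta$
so that the short orbits cross the part of the box over $W_0$ only along
finitely many disjoint surfaces $\{w=w_k(I)\}$. We can arrange that the
$w_k$ do not depend on $I$. Indeed, take a $C^0$-small compactly supported
Hamiltonian $P(I,w)$ on $W$, with $I$ as time, whose flow $f_I$ takes
$w_k(0)$ to $w_k(I)$ for small $I$. For a suitable sign, the map
\[
(\theta,I,w)\mapsto\big(\theta\pm P(I,f_I(w)),\,I,\,f_I(w)\big)
\]
is symplectic and gives the desired coordinates. After slightly decreasing
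$T_0$ we again have a box, with $u$ supported in its core.

Let $\pi:W\to W$ be a smooth map, uniformly close to the identity and
equal to $w_k$ near each $w_k$. Let $\chi(I)$ be a cut-off equal to $1$
near $0$, and let $\rho(w)$ be a cut-off supported in $\{|w|\leq1\}$ and
equal to $1$ near $0$. For small $r>0$ put
\[
u'=\chi(I)\,u(\theta,\pi(w)),\qquad
u_{\rm in}=\chi(I)\sum_ku(\theta,w_k)\,\rho\Big(\frac{w-w_k}{r}\Big),
\]
and $u_{\rm out}=u'-u_{\rm in}$. By the trivial bound, $N_c(u-u')$ is as
small as we wish when $\pi$ is close enough to the identity.

All neighborhoods of $c$ and of $s=0$ in the rest of the proof are
independent of $r$. On every level near $c$, the support of $u_{\rm out}$
meets no short orbit, and $\|u_{\rm out}\|\leq2\|u\|$.
Lemma~\ref{lem-aperiodic} and the iteration property give, for $c'$ near
$c$ and small $s$,
\[
\{F\circ\phi^s_{u_{\rm out}}>c'\}\prec\{F>c'-\eta|s|\},\qquad
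\eta=(C\|u\|+1)/\sqrt T.
\]
The function $u_{\rm in}$ is supported in columns of size $r$. So for
small $r$ Proposition~\ref{prop-column} gives
\[
\{F\circ\phi^s_{u_{\rm in}}>c'\}\prec\{F>c'-2Rr^2/T_0\}.
\]

In the region $\{\chi=1\}$ both $u'$ and $u_{\rm in}$ are independent of
$I$, and $u'$ is independent of $w$ near $\supp u_{\rm in}$. Hence they
commute there. All three flows change $F$ at speed at most $2\|u\|$. It
follows that for $c'$ near $c$ and small $s$
\begin{align*}
\{F\circ\phi^s_{u'}>c'\}
&=\{F\circ\phi^s_{u_{\rm in}}\circ\phi^s_{u_{\rm out}}>c'\}\\
&\prec\{F>c'-2Rr^2/T_0-\eta|s|\}.
\end{align*}
For each $s\neq0$ choose $r$ with $2Rr^2/T_0<\eta|s|$. This shows that
$N_c(u')\leq2\eta$, and hence $N_c(u)\leq2\eta$. Now let $T\to\infty$.
\Qed

Finally, we need Robinson's Kupka--Smale theorem for Hamiltonian systems
\cite{Ro}. It implies that {\it for a $C^\infty$-generic function, almost
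every level is good}.

\medskip
\noindent {\bf Proof of Theorem~\ref{thm-proper}:} Every element of
$\Ham(M)$ is a uniform limit of products of time-one maps of autonomous
Hamiltonians supported in a fixed compact set. Since $\zeta$ is Lipschitz,
it suffices to consider $\phi=\phi^1_u$.

Let $U$ be open, and let $0\leq G\leq1$ be compactly supported in $U$.
Choose a generic $F$ such that $F>\frac23$ on $\supp G$ and
$\{F\geq\frac14\}$ is a compact subset of $U$. By Lemma~\ref{lem-good},
the open set
\[
\{c\in(\tfrac13,\tfrac23):\ N_c(u)<\tfrac14\}
\]
has measure $\frac13$. So it contains finitely many disjoint closed
intervals $[a_i,b_i]$ of total length $\frac14$. Put $s_i=4(b_i-a_i)$, so
that $\sum s_i=1$. The iteration property gives
$\{F\circ\phi_u^{s_i}>b_i\}\prec\{F>a_i\}$. Combining these relations,
from the highest interval to the lowest, we obtain
\[
\{F\circ\phi>\tfrac23\}\prec\{F>\tfrac13\}.
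\]
Therefore
\[
\zeta(G\circ\phi)\leq\tau(\{F\circ\phi>\tfrac23\})\leq\tau(U).
\]
Taking the supremum over $G$, we get $\tau(\phi^{-1}U)\leq\tau(U)$. The
same argument for $\phi^{-1}$ gives the opposite inequality. Thus $\tau$
is invariant, and by \eqref{eq-layer} so is $\zeta$. This also completes
the proof of Theorem~\ref{thm-structure}. \Qed

\section{On the physical meaning and further questions}
\label{sec-discussion}

In quantum mechanics, additivity on simultaneously measurable observables
implies linearity, except on the Hilbert space of dimension two.
Theorem~\ref{thm-gleason} gives the same picture for classical particles
in Euclidean space. With at least two degrees of freedom, every monotone
normalized assignment of expectation values which is additive on
Poisson-commuting observables comes from a probability distribution on
phase space. In particular, the only dispersion-free states are the
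points. The exceptional case is that of one degree of freedom.

Theorem~\ref{thm-structure} describes what can happen on other phase
spaces of dimension at least four. The non-linear part of a quasi-state is
stationary for every Hamiltonian evolution, so it cannot be localized in a
displaceable region. For example, there is no non-linear symplectic
quasi-state which depends only on the restriction of functions to a
displaceable compact set. This follows from Corollary~\ref{cor-full}, and
it rules out local constructions of the kind that exist on surfaces.

We conclude with two questions. The first concerns the finiteness of the
mass, which was essential in the proof of Theorem~\ref{thm-gleason}.

\begin{question}
Is there a non-linear functional on $C_c^\infty(\R^{2n})$, $n\geq2$, which
is monotone and strongly quasi-additive but has infinite mass?
\end{question}

The quasi-states of \cite{EP} are derivatives of quasi-morphisms, and this
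is the source of their invariance. We have shown that the invariance needs
no such explanation.

\begin{question}
Does every proper symplectic quasi-state on a closed manifold of dimension
at least four come from a homogeneous quasi-morphism on the universal
cover of $\Ham(M)$?
\end{question}

\end{document}
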